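\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\de}{\mathrm d}
\newcommand{\del}{\partial}
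\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\IP}[1]{\langle#1\rangle}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\title[Exact abelianization and the ends of the moduli space]{Exact Abelianization and the Ends of the Moduli Space of $\mathrm{SL}(n,\C)$-Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each solution of the $SU(n)$-Hitchin equations we attach a (projectively) flat abelian connection on the smooth part of its spectral curve. No limit is involved, and the holonomies give exact moment maps for the Hitchin flows. We use them to write a formula for the Hitchin metric that holds at every scale, and to compactify the moduli space by adding one real torus for each direction in the Hitchin base. Over any reduced spectral curve, however singular, this torus is exactly the set of gauge-theoretic limits of solutions. In every direction, each far-out Hitchin fiber, smooth or not, maps onto the torus, and its volume measure approaches Haar measure at an exponential rate.
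\end{abstract}

\maketitle

\section{Introduction}

Along a divergent sequence in the Hitchin moduli space $\cM$ the Higgs fields become large, and the rescaled spectral curves subconverge to a curve $\Sigma_0$. In this paper we describe the solutions when $\Sigma_0$ is allowed to be singular.

For smooth $\Sigma_0$ the solutions are well understood. They were constructed by gluing in rank two by Mazzeo--Swoboda--Weiss--Witt \cite{MSWW16} and in higher rank by Fredrickson \cite{F18}, and Mochizuki--Szab\'o \cite{MS} treated all smooth curves, locally uniformly. These descriptions underlie the proofs \cite{MSWW19,F20,Moc23} that the Hitchin metric approaches the semiflat metric, as Gaiotto--Moore--Neitzke predicted \cite{GMN10,GMN13}. Global questions about $\cM$ also involve the singular directions, where much less is known. In rank two, Taubes proved a compactness theorem \cite{Tau} and Mochizuki found the limit along each ray \cite{Moc16}. He--Mazzeo--Na--Wentworth then showed that the limits along rays miss part of the boundary \cite{HMNW}. To our knowledge the boundary itself has not been identified, even in rank two.

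We do not build approximate solutions. Instead we show that every solution has an exact abelian counterpart, and we control this counterpart on an entire Hitchin fiber at once by using the hyperk\"ahler structure.

\subsection{Fixed data}\label{sec:fixed}

Throughout, $C$ is a compact Riemann surface of genus $g\geq2$ with a conformal metric, and $(E,h_0)$ is a hermitian vector bundle on $C$ of rank $n\geq 2$ and arbitrary degree $d$. We fix a unitary connection on $\Det E$ whose curvature $n\kappa$ is a constant multiple of the area form. A \emph{solution} is a unitary connection $A$ inducing the fixed connection on $\Det E$, together with a field $\Phi\in\Omega^{1,0}(\mathfrak{sl}(E))$, such that
\begin{equation}\label{eq:hitchin}
\delbar_A\Phi=0,\qquad F_A+[\Phi,\Phi^\dagger]=\kappa\,\mathrm{Id}.
\end{equation}
The space $\cM$ consists of solutions modulo special unitary gauge transformations, with the $C^\infty$ topology.

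At an irreducible solution, a tangent vector is a pair $u=(\alpha,\phi)\in\Omega^{0,1}(\mathfrak{sl}(E))\oplus\Omega^{1,0}(\mathfrak{sl}(E))$. The corresponding variation $\dot A=\alpha-\alpha^\dagger$, $\dot\Phi=\phi$ solves the linearized equations and is orthogonal to the gauge orbit. Hitchin's hyperk\"ahler structure \cite{Hi87a} is given by $Iu=\I u$, by $J(\alpha,\phi)=(\I\phi^\dagger,-\I\alpha^\dagger)$, and by
\[
\IP{u,u'}=\I\int_C\tr(\phi\wedge\phi'^\dagger-\alpha\wedge\alpha'^\dagger),\qquad
\Omega(u,u')=\int_C\tr(\phi\wedge\alpha'+\alpha\wedge\phi').
\]
The Hitchin metric is $g_{L^2}=\mathrm{Re}\IP{\cdot,\cdot}$, its K\"ahler form is $\omega=g_{L^2}(I\cdot,\cdot)$, and
\begin{equation}\label{eq:OmegaJ}
\Omega(u,Ju')=\IP{u,u'}.
\end{equation}
On $\cM$, types of forms and the operator $\delbar$ always refer to $I$. The holonomy of a connection $\de+a$ on a line bundle is $\exp(-\oint a)$.

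\subsection{Summary of results}

Let $b_0$ be any nonzero point of the Hitchin base. We study all fibers $\Hit^{-1}(t\cdot b)$ with $b$ near $b_0$, in four steps.
\begin{itemize}
\item We define a compact torus $\cT_{b_0}$ of \emph{balanced} line bundles on the smooth part of $\Sigma_0$ (\S\ref{sec:limiting}). If $b_0$ is reduced, its points are the solutions of the decoupled equations that obey one monodromy condition at each singular or ramification point of $\Sigma_0$.
\item Given a solution, we project $A$ onto generalized eigenspaces of $\Phi$ and take determinants. The curvature of the resulting connection is exactly a multiple of $\kappa$ (Proposition \ref{prop:flat}). The phases of its holonomies $\cX_\gamma$ define a point $\Theta(A,\Phi)\in\cT_{b_0}$.
\item We prove the identity $\delbar\log\cX_\gamma=\I\,\de a_\gamma\circ J$, where $a_\gamma$ is the period of the spectral curve over $\gamma$ (Theorem \ref{thm:moment}). It yields a formula for $g_{L^2}$ at every scale (Corollary \ref{cor:metric}). It also forces $\Theta$ to be onto on every fiber, and $\cX_\gamma$ to have mean zero (Proposition \ref{prop:fiber}).
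\item Only then do we let $t\to\infty$. The numbers $|\cX_\gamma|$ tend to $1$ exponentially fast, and Main Theorem \ref{thm:main} follows.
\end{itemize}

Here is the outcome. Suppose that $b_0$ is reduced, and let $b_j\to b_0$ and $t_j\to\infty$ be arbitrary. Then \emph{the limits of solutions in the fibers over $t_j\cdot b_j$ are precisely the points of $\cT_{b_0}$} (Corollary \ref{cor:limits}), and a solution drawn at random from these fibers becomes uniformly distributed on $\cT_{b_0}$. In rank two every $b_0\neq0$ is reduced and the monodromy condition is automatic, so every solution of the decoupled equations is a limit. Surjectivity and equidistribution hold for non-reduced $b_0$ as well, and the tori fit together into a compactification of $\cM$ in every rank and degree (Corollary \ref{cor:compact}). Finally, in coprime degree every end carries a torus action, of rank $\dim\cT_{b_0}$, which preserves $g_{L^2}$ up to an exponentially small mean-square error (Theorem \ref{thm:symmetry}).

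The sequence $b_j$ is prescribed. One may take $b_j=b_0$, so the results apply to the singular fibers themselves. Remark \ref{rem:scope} lists what we do not prove.

\begin{rem}
Several ingredients have earlier sources. The estimate in Lemma \ref{lem:decouple} is due to Simpson \cite{Sim90} and Mochizuki \cite{Moc16}; we include a short proof. The projected connection is the familiar next-to-leading term of WKB analysis, and our notation follows the twistor coordinates of \cite{GMN10,GMN13}. Near smooth cyclic directions, Huang--Su \cite{HS} use phases of traces as coordinates on the fibers. The vanishing argument in \S\ref{sec:fiber} is a holomorphic version of localization for a vector field without zeros \cite{DH,BV}. Corollary \ref{cor:metric} is in the spirit of Samols' formula for the vortex metric \cite{Sam}.
\end{rem}

\section{Spectral curves near a ray}

\subsection{Review of the Hitchin fibration}

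The characteristic polynomial of $\Phi$ defines
\[
\Hit:\cM\to\cB=\bigoplus_{k=2}^nH^0(C,K_C^k),\qquad N:=\dim_\C\cB=(n^2-1)(g-1).
\]
We write $t\cdot(q_2,\dots,q_n)=(t^2q_2,\dots,t^nq_n)$. Let $\pi:\Sigma_b\to C$ be the zero \emph{set} in $T^*C$ of the polynomial $b$. Let $\cB'\subset\cB$ be the locus where the polynomial cuts out a smooth reduced curve; it is the complement of a proper algebraic subset. We use the following standard facts \cite{Hi87a,Hi87b,BNR,Nit,Sim92}.
\begin{enumerate}
\item[(H1)] The map $\Hit$ is proper and onto. If $\gcd(n,d)=1$, then $\cM$ is a complete hyperk\"ahler manifold.
\item[(H2)] Over $\cB'$ all solutions are irreducible and $\Hit$ is a holomorphic submersion. Its fibers there are complex tori of dimension $N$, Lagrangian for $\Omega$.
\item[(H3)] For $b\in\cB'$, varying the tautological $1$-form $\lambda$ identifies $T_b\cB$ with the holomorphic $1$-forms on $\Sigma_b$ whose trace to $C$ is zero.
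\item[(H4)] For $b\in\cB'$, the curve $\Sigma_b$ is connected and $H_1(\Sigma_b;\Z)\to H_1(C;\Z)$ is onto. (As $\cB'$ is connected, this can be checked on a totally ramified cyclic cover.)
\end{enumerate}

For $b\in\cB'$, let $\nu_b$ be the probability measure on $\Hit^{-1}(b)$ proportional to $\omega^N$. For $b\notin\cB'$, let $\nu_b$ denote any weak limit of measures $\nu_{b'}$ with $b'\in\cB'$ tending to $b$. When $\gcd(n,d)=1$, continuity of fiber integration \cite{King} shows that there is only one such limit. It is the normalized volume measure of the fiber, with components counted according to their multiplicities.

\subsection{The charge lattice}

Let $b\neq0$, and let $Z_b\subset C$ be the finite set where the number of distinct eigenvalues drops. It is nonempty, since otherwise a difference of eigenvalues would be a nowhere vanishing holomorphic $1$-form on a finite unbranched cover of $C$. The curve $\Sigma_b^\circ=\Sigma_b\setminus\pi^{-1}(Z_b)$ is an unbranched cover of $C\setminus Z_b$. The multiplicity $m(\lambda)$ of an eigenvalue is locally constant on $\Sigma_b^\circ$, and we call $b$ \emph{reduced} if $m\equiv1$.

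We regard two kinds of cycles in $\Sigma_b^\circ$ as trivial. The first is the \emph{link} of a point $s\in\pi^{-1}(Z_b)$, which is the sum of small loops around $s$ in all branches through $s$. The second is the \emph{full preimage} of a cycle in $C\setminus Z_b$. Let $\Gamma_b$ be the quotient of $H_1(\Sigma_b^\circ;\Z)$ by these cycles. Poincar\'e duality gives $H_1(\Sigma_b^\circ;\Z)=H^1(\Sigma_b,\pi^{-1}(Z_b);\Z)$, so the exact sequence of the pair shows that
\begin{equation}\label{eq:Gamma}
\Gamma_b\cong H^1(\Sigma_b;\Z)/\pi^*H^1(C;\Z).
\end{equation}
For $b\in\cB'$ this group is free of rank $2N$, by (H3) and (H4).

\subsection{Local model near $b_0$}\label{sec:local}

Fix $b_0\neq0$, and write $\Sigma_0$ and $Z_0$ for $\Sigma_{b_0}$ and $Z_{b_0}$. Choose small disjoint closed disks $\bD_p$ around the points $p\in Z_0$. Over $\bD_p$, the curve $\Sigma_0$ is then a disjoint union of contractible pieces, one for each $s\in\pi^{-1}(p)$. Put
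\[
C^\ext=C\setminus\bigcup_p\mathrm{int}\,\bD_p,\qquad \Sigma^\ext=\Sigma_0|_{C^\ext}.
\]
The surface $\Sigma^\ext$ is a deformation retract of $\Sigma_{b_0}^\circ$.

Choose a ball $U\subset\cB$ around $b_0$ so small that the eigenvalues of every $b\in U$ fall into uniformly separated \emph{clusters}, as follows. Over a neighborhood of $C^\ext$ there is one cluster, of size $m(\lambda)$, close to each eigenvalue $\lambda$ of $b_0$. Over $\bD_p$ there is one cluster for each $s\in\pi^{-1}(p)$. Sending an eigenvalue to the label of its cluster defines a map $r:\Sigma_b|_{C^\ext}\to\Sigma^\ext$.

Let $\gamma$ be a cycle in $\Sigma^\ext$, in general position. Its \emph{period}
\[
a_\gamma(b)=\oint_{r^{-1}\gamma}\lambda
\]
is holomorphic in $b\in U$. The operation $\gamma\mapsto r^{-1}\gamma$ takes links to boundaries and full preimages to full preimages. Hence it induces a homomorphism $\Gamma_{b_0}\to\Gamma_b$, and $a_\gamma$ depends only on the class $[\gamma]\in\Gamma_{b_0}$.

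\begin{lem}\label{lem:inject}
For $b\in U\cap\cB'$, the map $\Gamma_{b_0}\to\Gamma_b$ is injective. Consequently $\Gamma_{b_0}$ is free of rank at most $2N$, and $\de a_\gamma(b)\neq0$ for every nonzero $\gamma\in\Gamma_{b_0}\otimes\R$.
\end{lem}

\begin{proof}
Let $\cS=\{(b,\lambda):b\in U,\ \lambda\in\Sigma_b\}$. Since $K_C^n$ has no base points, $\cS$ is a complex manifold. Its part $\cS'$ over the connected set $U'=U\cap\cB'$ is a fiber bundle with connected fibers, and is the complement of a nowhere dense analytic subset. Thus $\cS$ is connected and $\pi_1(\cS')\to\pi_1(\cS)$ is onto.

Suppose that $[r^{-1}\gamma]=0$ in $\Gamma_b$. After subtracting a full preimage from $\gamma$, we may assume that $r^{-1}\gamma$ is null-homologous in $\Sigma_b$. Represent the class dual to $\gamma$ by a map $f:\Sigma_0\to U(1)$ which equals $1$ over the disks. Then $f\circ r$, extended by $1$, is a continuous map $\tilde f:\cS\to U(1)$. Its restriction to $\Sigma_b$ is dual to $r^{-1}\gamma$. So this restriction has a logarithm $\ell_b$ for one $b\in U'$, and therefore for all of them.

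Pick $p\in Z_0$ and consider
\[
n\ell_b-\sum_{\lambda\in\pi^{-1}(p)}\ell_b(\lambda),
\]
where the sum is taken with multiplicities. This function does not depend on the choice of $\ell_b$, so it is continuous on $\cS'$. It is a logarithm of $\tilde f^n$, because $\tilde f=1$ over $p$. It follows that $\tilde f^n$ has a logarithm on $\cS$, and in particular on $\Sigma_0$. Since $H^1(\Sigma_0;\Z)$ has no torsion, $[\gamma]=0$.

For the last assertion, note that the trace-free holomorphic forms on $\Sigma_b$ and their conjugates span the annihilator of the full preimages. By (H3), a real class with $\de a_\gamma(b)=0$ therefore vanishes in $\Gamma_b\otimes\R$.
\end{proof}

\section{Limiting configurations}\label{sec:limiting}

Let $L$ be a line bundle on $\Sigma_b^\circ$. Define a line bundle $\Nm(L)$ on $C\setminus Z_b$ by taking the tensor product of the lines $L_\lambda$ along each fiber of $\pi$. We use the convention that interchanging adjacent factors $L_\lambda$ and $L_\mu$ costs the sign $(-1)^{m(\lambda)m(\mu)}$. With this convention, $\Nm(\det F)=\det\pi_*F$ for any bundle $F$ of rank $m$. For $s\in\pi^{-1}(p)$ with $p\in Z_b$, define $\Nm_s(L)$ on a punctured disk around $p$ in the same way, using only the sheets that tend to $s$. Let $n_s$ be the multiplicity of the eigenvalue $s$ at $p$.

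\begin{defn}\label{def:balanced}
A \emph{balanced line bundle} over $b$ is a hermitian line bundle $L\to\Sigma_b^\circ$ with a unitary connection of curvature $m\,\pi^*\kappa$, such that:
\begin{enumerate}
\item[(B1)] $\Nm(L)$ is isomorphic to $\Det E$ as a hermitian line bundle with connection;
\item[(B2)] for each $s$, the holonomy of $\Nm_s(L)$ around a small disk $\bD\ni p$ is $\exp(-n_s\int_\bD\kappa)$. Equivalently, $\Nm_s(L)$ extends smoothly over $p$ with its connection.
\end{enumerate}
We write $\cT_b$ for the set of isomorphism classes.
\end{defn}

Conditions (B1) and (B2) prescribe the holonomy of $L$ on the full preimages and on the links, and on nothing else. Construction \ref{con:theta} below shows that $\cT_b$ is nonempty. Hence $\cT_b$ is a torsor over $\mathrm{Hom}(\Gamma_b,U(1))$. By Lemma \ref{lem:inject} and \eqref{eq:Gamma}, it is a compact connected torus, with
\[
\dim_\R\cT_b=\mathrm{rank}\,H^1(\Sigma_b;\Z)-2g.
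\]

Now let $b$ be reduced. A \emph{limiting configuration} over $b$ is a pair $(A,\Phi)$ on $C\setminus Z_b$ which has characteristic polynomial $b$, induces the fixed connection on $\Det E$, and solves the decoupled equations
\begin{equation}\label{eq:decoupled}
\delbar_A\Phi=0,\qquad F_A=\kappa\,\mathrm{Id},\qquad[\Phi,\Phi^\dagger]=0.
\end{equation}
The eigenprojections of such a $\Phi$ are holomorphic and hermitian, hence parallel. So $(A,\Phi)$ is the direct image of its eigenline bundle $L$, with $\Phi$ acting by $\lambda$. This identifies gauge classes of limiting configurations with classes of line bundles of curvature $\pi^*\kappa$ satisfying (B1). We call the configuration \emph{balanced} if (B2) holds too.

\begin{ex}
If $b\in\cB'$, then (B2) says that $L$ has monodromy $(-1)^{K-1}$ at a point where $\pi$ is $K:1$. This is the parabolic weight $\frac{1-K}2$ of \cite{F18}. At a singular point with several branches, (B2) fixes only the product of their monodromies.
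\end{ex}

\begin{ex}\label{ex:rank2}
Let $n=2$. A single point $s$ lies over each $p\in Z_b$, so (B2) follows from (B1). The dimension of $\cT_b$ is $2g-2+|Z_b|$ if $\Sigma_b$ is irreducible, and $2g-1+|Z_b|$ otherwise. If $\Sigma_b$ has exactly one node, the monodromy on one branch of the node takes every value in $U(1)$. Limits along rays produce only finitely many of these values \cite{Moc16,HMNW}.
\end{ex}

\section{The abelian connection}\label{sec:abelian}

We keep the notation of \S\ref{sec:local} and set $\cM_t=\Hit^{-1}(t\cdot U)$. In this section $t>0$ is arbitrary. We regard $a_\gamma$ as the function $(A,\Phi)\mapsto t\,a_\gamma(b)$ on $\cM_t$, where $\Hit(A,\Phi)=t\cdot b$.

\subsection{Construction}

Let $(A,\Phi)\in\cM_t$. For $\lambda\in\Sigma^\ext$, let $P_\lambda$ be the spectral projection of $\Phi/t$ belonging to the cluster near $\lambda$. It is a contour integral of the resolvent, so locally on $C$ it is a holomorphic endomorphism commuting with $\Phi$. In general it is not hermitian. The images of the $P_\lambda$ form a bundle $F\to\Sigma^\ext$ of rank $m$, with $\pi_*F=E|_{C^\ext}$. Give $F$ the connection $P\circ\de_A$, and let $\nabla^\ab$ be the induced connection on $\det F$.

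\begin{prop}\label{prop:flat}
The curvature of $\nabla^\ab$ is $m\,\pi^*\kappa$. Moreover, $(\det F,\nabla^\ab)$ has the holonomies prescribed by \textup{(B1)} and \textup{(B2)}.
\end{prop}

\begin{proof}
For any connection and any projection $P$, the curvature of the determinant of the projected connection is
\begin{equation}\label{eq:curv}
\tr(PF_A)+\tr(P\,\de_AP\wedge\de_AP).
\end{equation}
Here $\de_AP$ has type $(1,0)$, so the second term vanishes. Since $P$ commutes with $\Phi$, we have $\tr(P[\Phi,\Phi^\dagger])=0$. By \eqref{eq:hitchin}, the first term is therefore $m\kappa$.

The connection $\sum_\lambda P_\lambda\circ\de_A\circ P_\lambda$ differs from $\de_A$ by a block off-diagonal term, so the two have the same determinant. This gives (B1). The cluster labeled by $s$ defines a holomorphic projection $P_s$ on the whole disk $\bD_p$. The computation above shows that $\det(\im P_s)$ has curvature $n_s\kappa$ on $\bD_p$. Along $\del\bD_p$ this bundle with connection is $\Nm_s(\det F)$, again because off-diagonal terms have no trace. Stokes' theorem gives (B2).
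\end{proof}

\begin{construction}\label{con:theta}
For a cycle $\gamma$ in $\Sigma^\ext$, let $\cX_\gamma(A,\Phi)\in\C^*$ be the holonomy of $\nabla^\ab$ along $\gamma$. The unitary part of $\nabla^\ab$, with respect to any hermitian metric on $\det F$, has curvature $m\,\pi^*\kappa$ and holonomies $\cX_\gamma/|\cX_\gamma|$. Up to isomorphism it extends uniquely to a balanced line bundle on $\Sigma_{b_0}^\circ$. This defines a continuous map
\[
\Theta=\Theta_{b_0}:\cM_t\to\cT_{b_0}.
\]
Shrinking the disks and $U$ merely restricts $\Theta$ to a smaller domain.
\end{construction}

\subsection{Variation of the holonomies}

On the irreducible locus of $\cM_t$, define the holomorphic Hamiltonian vector field $v_\gamma$ by $\Omega(v_\gamma,\cdot)=\de a_\gamma$. By (H2) and density, it is tangent to the Hitchin fibers.

\begin{thm}\label{thm:moment}
On the irreducible locus of $\cM_t$,
\begin{equation}\label{eq:moment}
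\delbar\log\cX_\gamma=\I\,\de a_\gamma\circ J=\I\IP{v_\gamma,\cdot}=2\,\iota_{v_\gamma^{1,0}}\,\omega.
\end{equation}
\end{thm}

\begin{proof}
Take a path of solutions with tangent vector $u=(\alpha,\phi)$. Apply \eqref{eq:curv} on the product of $\Sigma^\ext$ with the parameter interval, and contract with the parameter direction. This gives
\[
\de\log\cX_\gamma(u)=-\oint_\gamma\Big(\tr(P\alpha)-\tr(P\alpha^\dagger)+\tr\big(P[\dot P,\de_AP]\big)\Big).
\]
The projection $P$ is pointwise a holomorphic function of $\Phi$, so $\dot P$ is complex linear in $\phi$. Hence only the middle term is antilinear in $u$, and
\[
\delbar\log\cX_\gamma(u)=\oint_\gamma\tr(P\alpha^\dagger).
\]
On the other hand, $a_\gamma=\oint_\gamma\tr(P\Phi)$. Since $\dot P$ is block off-diagonal, $\tr(\dot P\Phi)=0$, and so $\de a_\gamma(u)=\oint_\gamma\tr(P\phi)$. Replacing $u$ by $Ju$ gives $\de a_\gamma(Ju)=-\I\oint_\gamma\tr(P\alpha^\dagger)$. This proves the first equality. The second is \eqref{eq:OmegaJ}. The third holds because $\frac{\I}{2}\IP{v,u}$ is the part of $\omega(v,u)=\mathrm{Re}(\I\IP{v,u})$ that is antilinear in $u$.
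\end{proof}

\subsection{A formula for the Hitchin metric}

The structures $I$ and $\Omega$, the periods $a_\gamma$ and the fields $v_\gamma$ all belong to the moduli space of Higgs bundles, and do not involve the harmonic metric. The holonomies $\cX_\gamma$ supply the rest of the hyperk\"ahler structure.

\begin{cor}\label{cor:metric}
Let $b_0\in\cB'$, and choose cycles $\gamma_1,\dots,\gamma_N$ whose periods $a_j$ are coordinates on $U$. Write $v_j$ and $\cX_j$ for the associated vector fields and holonomies, and set
\[
y_j=\delbar\log\cX_j,\qquad H_{jk}=-\I\,y_j(v_k).
\]
Then $H$ is a positive hermitian matrix, and on $\cM_t$, for every $t>0$,
\begin{equation}\label{eq:metric}
g_{L^2}(u,u)=\sum_{j,k}(H^{-1})_{jk}\Big(\overline{\de a_j(u)}\,\de a_k(u)+\overline{y_j(u)}\,y_k(u)\Big).
\end{equation}
\end{cor}

\begin{proof}
By \eqref{eq:moment}, $H_{jk}=\IP{v_j,v_k}$. The $v_j$ form a basis of the vertical space $V$. As $V$ is Lagrangian, \eqref{eq:OmegaJ} shows that the tangent space is the orthogonal sum $V\oplus JV$. Thus $\|u\|^2$ is the sum of the squared norms of the projections of $u$ and $Ju$ to $V$. These projections are determined by $\IP{v_j,u}=-\I y_j(u)$ and $\IP{v_j,Ju}=-\de a_j(u)$.
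\end{proof}

\begin{rem}
For $b_0\in\cB'$, we can compare $\nabla^\ab$ with the Chern connection of the limiting metric $h_\ell$ of \cite{F18}. Near a ramification point, write $z=w^K$. In a suitable holomorphic frame, the right and left eigenvectors of $\Phi$ are
\[
e=(1,w,\dots,w^{K-1})^T,\qquad e^\vee=\tfrac1K(1,w^{-1},\dots,w^{1-K}).
\]
The connection matrix of $A$ is $O(1)\,\de z=O(w^{K-1})\,\de w$. So in the frame $e$, the form of $\nabla^\ab$ is $e^\vee\de e+O(1)\,\de w=\frac{K-1}2\frac{\de w}w+O(1)\,\de w$. The connection of $h_\ell$ has the same pole, the same $(0,1)$-part and the same curvature. The two therefore differ by a holomorphic $1$-form on the compact spectral curve. By \eqref{eq:metric}, the nonlinear equation affects the Hitchin metric only through this $1$-form.
\end{rem}

\section{Properties of the holonomies}\label{sec:fiber}

\subsection{Exact statements on a fiber}

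\begin{prop}\label{prop:fiber}
Let $b\in U$ and $t>0$. Then $\Theta$ maps $\Hit^{-1}(t\cdot b)$ onto $\cT_{b_0}$, and
\begin{equation}\label{eq:mean}
\int\cX_\gamma\,\de\nu_{t\cdot b}=0\qquad\text{whenever }[\gamma]\neq0\text{ in }\Gamma_{b_0}.
\end{equation}
\end{prop}

\begin{proof}
The maps $\Theta$ and $\cX_\gamma$ are continuous and $\Hit$ is proper, so both statements pass to limits in $b$. We may therefore assume that $b\in\cB'$. The fiber $Y=\Hit^{-1}(t\cdot b)$ is then a complex torus. For nonzero $\gamma\in\Gamma_{b_0}\otimes\R$, the field $v_\gamma$ is holomorphic on $Y$, hence translation invariant. It is nonzero by Lemma \ref{lem:inject}.

Let $\gamma$ be an integral cycle with nonzero class, and put $w=v_\gamma^{1,0}$. Choose a holomorphic $1$-form $\xi$ on $Y$ with $\xi(w)=1$. Contracting the equation $\xi\wedge\omega^N=0$ with $w$ gives $\omega^N=N\,\xi\wedge\iota_w\omega\wedge\omega^{N-1}$. By \eqref{eq:moment}, we have on $Y$
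\[
\cX_\gamma\,\omega^N=\tfrac N2\,\xi\wedge\delbar\cX_\gamma\wedge\omega^{N-1}
=\tfrac N2\,\xi\wedge\de\cX_\gamma\wedge\omega^{N-1}.
\]
The second equality holds for reasons of type. The last form is exact, which proves \eqref{eq:mean}.

For surjectivity, choose cycles $\gamma_j$ representing a basis of $\Gamma_{b_0}$. Let $\gamma=\sum c_j\gamma_j$ be a nonzero real combination, and let $\sigma=\sum c_j\,\de\log\cX_{\gamma_j}$. This is a closed form on $Y$, and \eqref{eq:moment} gives $\sigma^{0,1}(v_\gamma)=\I\|v_\gamma\|^2$. So the average of $\sigma$ over all translations is a nonzero invariant form, and $\sigma$ is not exact. Since $\sigma$ is cohomologous to $\I\sum c_j\,\de\arg\cX_{\gamma_j}$, the map
\[
\Theta^*:H^1(\cT_{b_0};\R)\to H^1(Y;\R)
\]
is injective. Both cohomology rings are exterior algebras on $H^1$, so $\Theta^*$ does not kill the top class of $\cT_{b_0}$. A map that missed a point would kill it.
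\end{proof}

\subsection{Estimates for large $t$}

From now on $t\geq1$. The positive constants $c$, $c_k$ and $\delta$ depend on the choices made in \S\ref{sec:local}, but not on $t$, on $b\in U$ or on the solution. They may change from line to line.

\begin{lem}\label{lem:decouple}
Every solution in $\cM_t$ satisfies $|\nabla_A^k\Phi|\leq c_kt^{k+1}$ on $C$ for $k\geq0$. On $C^\ext$ it satisfies
\[
|P_\lambda-P_\lambda^\dagger|\leq c\,\e^{-\delta t},\qquad|\nabla_A^kP_\lambda|\leq c_k\,\e^{-\delta t}\quad(k\geq1).
\]
In particular, $\big|\log|\cX_\gamma|\big|\leq c\,\mathrm{length}(\gamma)\,\e^{-\delta t}$.
\end{lem}

\begin{proof}
The eigenvalues of $\Phi$ are $O(t)$, and a normal nilpotent matrix is zero. By homogeneity, $|\Phi|^4\leq c(|[\Phi,\Phi^\dagger]|^2+t^4)$. At a maximum of $|\Phi|$, the Weitzenb\"ock formula for \eqref{eq:hitchin} gives $|[\Phi,\Phi^\dagger]|^2\leq c|\Phi|^2$. Hence $|\Phi|\leq ct$. Now dilate a disk of radius a small multiple of $1/t$ to unit size. The Higgs field and the curvature become uniformly small. In a Coulomb gauge \cite{Uhl}, elliptic regularity then bounds all derivatives of the dilated solution. This proves the first assertion.

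Work in a coordinate square $|x|,|y|\leq\rho$ of fixed size near $C^\ext$. Write $z=x+\I y$, $\Phi=f\,\de z$ and $P=P_\lambda$. Since $f/t$ is bounded and the clusters are uniformly separated, $P$ is bounded. For the same reason, $\mathrm{ad}(f/t)$ has a bounded inverse on the off-diagonal blocks defined by $P$ and $1-P$. In a unitary basis adapted to $\im P$, we have $P=\left(\begin{smallmatrix}1&R\\0&0\end{smallmatrix}\right)$. Set
\[
\psi=|P|^2-m=|R|^2=\tfrac12|P-P^\dagger|^2.
\]
The lower left block of $(1-P)P^\dagger P$ is $R^\dagger$, so
\[
|R|\leq|(1-P)P^\dagger P|\leq\frac ct\,|[f,P^\dagger]|=\frac ct\,|[f^\dagger,P]|.
\]
Since $P$ is holomorphic and commutes with $f$, equation \eqref{eq:hitchin} gives
\begin{equation}\label{eq:bochner}
\del_z\del_{\bar z}\psi=|\nabla_zP|^2+|[f^\dagger,P]|^2\geq|\nabla_zP|^2+\tfrac14\epsilon^2t^2\psi
\end{equation}
for some fixed $\epsilon>0$. Compare $\psi$ with $(\sup\psi)(\cosh\epsilon tx+\cosh\epsilon ty)/\cosh\epsilon t\rho$. The maximum principle shows that $\psi\leq c\,\e^{-\delta t}$ on the square of half the size. Integrating \eqref{eq:bochner} against a cutoff function bounds $\nabla_AP$ in $L^2$ by $c\,\e^{-\delta t}$ on a smaller square.

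On the dilated disks, all derivatives of $\nabla_AP$ are bounded. Interpolation turns the $L^2$ bound into $C^k$ bounds, with $\delta$ halved. Undoing the dilation costs a power of $t$, which we absorb by decreasing $\delta$ once more. Finally, $\nabla^\ab$ is induced by the connection
\begin{equation}\label{eq:D}
D=\de_A+\sum_\lambda P_\lambda\,\de_AP_\lambda,
\end{equation}
which differs from a unitary connection by $O(\e^{-\delta t})$. This gives the bound on $\log|\cX_\gamma|$.
\end{proof}

\section{The ends of the moduli space}

\subsection{Main Theorem}

\begin{mainthm}\label{thm:main}
Let $b_0\in\cB$ be nonzero, and choose $C^\ext$ and $U$ as in \S\ref{sec:local}. There are positive constants $c$, $c_k$ and $\delta$ such that the following hold for every $b\in U$ and every $t\geq1$.
\begin{enumerate}
\item[(a)] The map $\Theta:\Hit^{-1}(t\cdot b)\to\cT_{b_0}$ is onto.
\item[(b)] Let $\mu$ be the invariant probability measure on $\cT_{b_0}$. For every smooth function $f$ on $\cT_{b_0}$,
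\[
\left|\int f\circ\Theta\,\de\nu_{t\cdot b}-\int f\,\de\mu\right|\leq c\,\|f\|_{C^{2N+2}}\,\e^{-\delta t}.
\]
\item[(c)] Suppose that $b_0$ is reduced. Each solution $(A,\Phi)$ over $t\cdot b$ determines a balanced limiting configuration $(A^\sharp,\Phi^\sharp)$ over $t\cdot b$, whose eigenline bundle agrees with $\Theta(A,\Phi)$ over $C^\ext$. For every $k\geq0$,
\[
|\nabla_A^k(A-A^\sharp)|+|\nabla_A^k(\Phi-\Phi^\sharp)|\leq c_k\,\e^{-\delta t}\quad\text{on }C^\ext.
\]
\end{enumerate}
\end{mainthm}

\begin{proof}
Part (a) is contained in Proposition \ref{prop:fiber}.

For (b), choose cycles $\gamma_1,\dots,\gamma_q$ representing a basis of $\Gamma_{b_0}$, where $q\leq2N$. The holonomies along them identify $\cT_{b_0}$ with $U(1)^q$. Given a nonzero $\ell\in\Z^q$, let $\gamma=\sum\ell_j\gamma_j$, and let $\chi_\ell$ be the corresponding character. Then $\chi_\ell\circ\Theta=\cX_\gamma/|\cX_\gamma|$. By \eqref{eq:mean} and Lemma \ref{lem:decouple},
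\[
\left|\int\chi_\ell\circ\Theta\,\de\nu_{t\cdot b}\right|
\leq\min\Big(1,\ \sup\big||\cX_\gamma|-1\big|\Big)\leq c\,|\ell|\,\e^{-\delta t}.
\]
Expand $f$ in a Fourier series and use $\sum_\ell|\ell|\,|\hat f(\ell)|\leq c\|f\|_{C^{q+2}}$.

For (c), note that every cluster over $C^\ext$ is a single eigenvalue, and that $b$ is reduced. The eigenprojections $P_\lambda$ and the connection $D$ of \eqref{eq:D} are defined on all of $C\setminus Z_b$. Put $G=\sum_\lambda P_\lambda^\dagger P_\lambda$, and note that $G\geq1/n$. Since $GP_\lambda=P_\lambda^\dagger G$, the projections $G^{1/2}P_\lambda G^{-1/2}$ are hermitian. Define
\[
\Phi^\sharp=G^{1/2}\Phi\,G^{-1/2},\qquad A^\sharp=\text{the unitary part of }G^{1/2}\circ D\circ G^{-1/2}.
\]
The eigenlines of $\Phi^\sharp$ are orthogonal, and they are parallel for $A^\sharp$. On each of them, $A^\sharp$ is a unitary part of $\nabla^\ab$. Conjugation by $G^{1/2}$ changes the determinant connection by the real form $-\frac12\de\log\det G$, which disappears when we take the unitary part. By Proposition \ref{prop:flat}, applied with $b$ in place of $b_0$, the pair $(A^\sharp,\Phi^\sharp)$ is a balanced limiting configuration. Over $C^\ext$ its eigenline bundle is $\Theta(A,\Phi)$ by construction. By Lemma \ref{lem:decouple}, both $G-1=\sum(P_\lambda^\dagger-P_\lambda)P_\lambda$ and $D-\de_A$ are exponentially small on $C^\ext$, together with all their derivatives. The estimate follows.
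\end{proof}

\subsection{The boundary of $\cM$}

In the next statement, convergence means smooth convergence on compact subsets of $C\setminus Z_0$, after gauge transformations over $C\setminus Z_0$.

\begin{cor}\label{cor:limits}
Let $b_0$ be reduced, and let $b_j\to b_0$ and $t_j\to\infty$. For any solutions $(A_j,\Phi_j)$ over $t_j\cdot b_j$, a subsequence of $(A_j,\Phi_j/t_j)$ converges, and every limit is a balanced limiting configuration over $b_0$. Conversely, each balanced limiting configuration over $b_0$ is the limit of such a sequence, for the given $b_j$ and $t_j$.
\end{cor}

\begin{proof}
Since $\cT_{b_0}$ is compact and $\Theta$ is onto on each fiber, it is enough to prove the following.

\smallskip
\noindent\textsc{Claim:} The pairs $(A_j,\Phi_j/t_j)$ converge if and only if $L_j=\Theta(A_j,\Phi_j)$ converges. The limit is then the direct image of $L=\lim L_j$.

\noindent\emph{Proof of Claim:} $\triangleright$ Suppose that $L_j\to L$. Over $\Sigma^\ext$, the bundle $L_j$ is isomorphic to $L$ with its connection changed by closed forms that tend to zero smoothly. Taking direct images gives unitary gauge transformations $g_j$ over $C^\ext$, after which $(A_j^\sharp,\Phi_j^\sharp/t_j)$ converges smoothly to the direct image of $L$. All these connections have the same determinant, so $\de\log\det g_j\to0$. For large $j$ we may therefore divide $g_j$ by an $n$th root of $\det g_j$, and then extend it to $C\setminus Z_0$. By Theorem \ref{thm:main}(c), $(A_j,\Phi_j/t_j)$ has the same limit on $C^\ext$. Now shrink the disks and take a diagonal sequence of gauge transformations.

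Conversely, suppose that the pairs converge. Then so do the eigenprojections and the holonomies $\cX_\gamma$, and hence so does $L_j$. By Lemma \ref{lem:decouple}, the limiting projections are hermitian and parallel. So the limit is the direct image of a line bundle with the holonomies of $\lim L_j$. $\triangleleft$
\end{proof}

Let $\mathbb S\subset\cB$ be the unit sphere of a norm for which the summands of $\cB$ are orthogonal. It meets each ray $\R^+\cdot b$, $b\neq0$, exactly once.

\begin{cor}\label{cor:compact}
The set $\overline\cM=\cM\sqcup\bigsqcup_{b\in\mathbb S}\cT_b$ has a compact Hausdorff topology in which $\cM$ is open and dense. Solutions $x_j$ over $t_j\cdot b_j$, with $b_j\in\mathbb S$, converge to $L\in\cT_{b_0}$ exactly when
\[
t_j\to\infty,\qquad b_j\to b_0,\qquad\Theta_{b_0}(x_j)\to L.
\]
If $b_0$ is reduced, this agrees with the convergence in Corollary \ref{cor:limits}.
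\end{cor}

\begin{proof}
The set $\overline\cM$ maps to the radial compactification $\cB\sqcup\mathbb S$. Fix $b_0\in\mathbb S$ and its ball $U$. For $b\in U\cap\mathbb S$ and $L\in\cT_b$, form the signed tensor product of the lines $L_\mu$ over each cluster $r^{-1}(\lambda)$. By (B2), it extends across the points of $Z_b$, and it determines a balanced line bundle over $b_0$. This defines a continuous map $\cT_b\to\cT_{b_0}$. Using these maps, we extend $\Theta_{b_0}$ to the part of $\overline\cM$ lying over $\{t\cdot b:b\in U\cap\mathbb S,\ 1<t\leq\infty\}$.

Give $\overline\cM$ the coarsest topology which contains the open sets of $\cM$ and makes the projection and all the extended maps $\Theta_{b_0}$ continuous. Near a direction $b\in U\cap\mathbb S$, the clusters of $b_0$ are unions of clusters of $b$. So there $\Theta_{b_0}$ is the composite of $\Theta_b$ with $\cT_b\to\cT_{b_0}$. It follows that a net converges to $L\in\cT_b$ exactly when its projection converges to the direction $b$ and its image under $\Theta_b$ converges to $L$. In particular, limits are unique. Every net has a convergent subnet, because $\Hit$ is proper and each $\cT_b$ is compact. Density follows from Theorem \ref{thm:main}(a), and the last assertion is the Claim above.
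\end{proof}

\subsection{Asymptotic symmetries of the Hitchin metric}

A semiflat metric is invariant under translations along the fibers. The part of this symmetry labeled by $\Gamma_{b_0}$ survives in every direction $b_0$.

\begin{thm}\label{thm:symmetry}
Assume that $\gcd(n,d)=1$, and let $U_1$ be a relatively compact subset of $U$. The vector fields $k_\gamma=-Iv_\gamma$ generate an action of the torus $(\Gamma_{b_0}\otimes\R)/2\pi n\,\Gamma_{b_0}$ on $\cM_t$. It preserves $I$, $\Omega$ and $\Hit$, and it is locally free over $\cB'$. For $t$ large and every $x\in\Hit^{-1}(t\cdot U_1)$, the unit ball $B(x,1)$ of the Hitchin metric lies in $\cM_t$, and
\[
\frac1{\vol B(x,1)}\int_{B(x,1)}|\mathcal L_{k_\gamma}g_{L^2}|^2\leq c_\gamma\,\e^{-2\delta t}.
\]
\end{thm}

\begin{proof}
The fields $k_\gamma$ are holomorphic Hamiltonian vector fields of commuting functions on the base. They are tangent to the compact fibers, and by Lemma \ref{lem:inject} they are independent over $\cB'$. It remains to check periodicity.

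Let $f:\Sigma^\ext\to U(1)$ be dual to $\gamma$ and equal to $1$ near the boundary, and write $\de f/f=2\pi\I\beta$. Let $\hat\beta$ be the trace-free part of $\sum_\lambda\beta_\lambda P_\lambda$, extended by zero over the disks. With the appropriate orientation of $f$, we have $\de a_\gamma(\alpha,\phi)=\int_C\tr(\phi\wedge\hat\beta)$. So on Higgs bundles, the flow of $k_\gamma$ is $(\delbar_A+\I s\hat\beta^{0,1},\Phi)$. At time $s=2\pi n$ this is isomorphic to $(\delbar_A,\Phi)$ by the automorphism $Q^n/\det Q$, where $Q=\sum_\lambda f(\lambda)P_\lambda$ is extended by the identity over the disks.

Along a unit speed path in $\cM_t$, the coefficient $q_k$ moves with $L^2$ speed at most $c\sup|\Phi|^{k-1}\leq ct^{k-1}$. Thus $t^{-1}\cdot\Hit$ moves with speed at most $c/t$, and $B(x,3)\subset\cM_t$ for $t$ large.

Put $\varrho=\log|\cX_\gamma|$. The imaginary part of \eqref{eq:moment} reads
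\[
\iota_{k_\gamma}\omega=\tfrac12\big(\de\arg\cX_\gamma+\de\varrho\circ I\big),
\qquad\text{so}\qquad
\sigma:=\mathcal L_{k_\gamma}\omega=\tfrac12\,\de(\de\varrho\circ I)=-\I\del\delbar\varrho.
\]
The flow preserves $\Omega^N\wedge\overline\Omega{}^N$, which is a constant multiple of $\omega^{2N}$. Hence $\sigma\wedge\omega^{2N-1}=0$. This says that $\varrho$ is harmonic. It also says that the closed $(1,1)$-form $\sigma$ is primitive, and therefore coclosed. Integrating by parts twice against cutoff functions of the distance to $x$, we obtain
\[
\int_{B(x,1)}|\sigma|^2\leq c\int_{B(x,2)}|\de\varrho|^2\leq c\int_{B(x,3)}\varrho^2.
\]
The metric is complete and Ricci-flat, so $\vol B(x,3)\leq3^{4N}\vol B(x,1)$ by the Bishop--Gromov inequality. Since $\mathcal L_{k_\gamma}g_{L^2}=\sigma(\cdot,I\cdot)$, the bound on $\varrho$ in Lemma \ref{lem:decouple} finishes the proof.
\end{proof}

For $b_0\in\cB'$ the torus acts transitively on the fibers, and sharper pointwise statements are known \cite{F20,Moc23}. For a curve with one node, the torus contains the circle symmetry of the Ooguri--Vafa model proposed in \cite{GMN10}. In rank two, the metric along certain subsystems inside the singular fibers is studied in \cite{HHL}.

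\begin{rem}\label{rem:scope}
If $b_0$ is not reduced, $\Theta$ records only the determinants of the generalized eigenbundles. Over such directions $\overline\cM$ is coarser than a compactification by gauge-theoretic limits would be, and we do not classify the nonabelian part of those limits. We also do not describe the solutions inside the disks $\bD_p$, and the exponent $\delta$ is not optimized.
\end{rem}

\end{document}
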